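\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\Br}{\operatorname{Br}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\chr}{\operatorname{char}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\mm}{\mathfrak m}
\newcommand{\xx}{\mathbf x}

\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}

\begin{document}
\title[Two-dimensional stable fields]{Two-dimensional stable fields of
arbitrary residual characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an excellent Henselian local domain of dimension
$d \in \{1,2\}$ with an algebraically closed residue field $k$, and let
$F$ be a finitely-generated extension of its fraction field, of
transcendence degree $2-d$. We show that the index of every central
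simple $F$-algebra equals its exponent. This was known for exponents
prime to $\chr(k)$. The result applies to function fields of curves over
the maximal unramified extension of $\mathbb Q_p$, and to the fraction
fields of $k[[X,Y]]$ and $W(k)[[X]]$. We deduce Serre's Conjecture II
for $F$, including type $E_8$, in case $\chr(F)=0$.
\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be a field, $\Br(E)$ its Brauer group, and $s(E)$ the class of
finite-dimensional central simple $E$-algebras. For $B \in s(E)$, the
exponent $\exp(B)$ divides the Schur index $\ind(B)$, and the two have
the same prime divisors. As in \cite{Ch}, we call $E$ \emph{stable} if
they are always equal, and \emph{absolutely stable} if all finite
extensions of $E$ are stable. Local and global fields are absolutely
stable. So are function fields of surfaces over algebraically closed
fields \cite{dJ,Li1,SdJ}. M.~Artin asked whether every field of type
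$C_2$ is stable; the answer is affirmative for algebras of exponent
$2^a3^b$ (see \cite{Ar}).

Two further families of two-dimensional fields are attached to a
Henselian local ring with an algebraically closed residue field $k$. The
first consists of the fraction fields of such rings of dimension $2$.
Here index and exponent coincide when the exponent is prime to
$p=\chr(k)$, by results of Ford and Saltman \cite{FS} and of
Colliot-Th\'el\`ene, Ojanguren and Parimala \cite{COP}. The second
consists of the function fields of curves over discrete valued fields
with residue field $k$. These are $C_2$-fields \cite{La}, and the same
conclusion, under the same restriction, is due to Lieblich \cite{Li2}
and to Harbater, Hartmann and Krashen \cite{HHK1}.

The $p$-primary case has remained open for both families, because
$p$-primary classes can be wildly ramified. For curves in mixed
characteristic, Parimala and Suresh \cite{PS} proved that $\ind(B)$
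divides $\exp(B)^2$. Over a complete base of characteristic $p$, the
same bound follows from Albert's theory of $p$-algebras. Zhao \cite{Zh}
obtained equality for a restricted set of classes on curves over
$k((t))$ with good reduction, defined in terms of Swan conductors. To
our knowledge, stability was unknown even for the rational function
field over the maximal unramified extension of $\mathbb Q_p$, $p \ge 5$.

The present paper settles the $p$-primary case. Its starting point is
Chipchakov's characterization \cite{Ch} of Henselian discrete valued
(HDV) stable fields. It shows that wild ramification does not destroy
stability when the residue field has degree at most $p$ over its $p$-th
powers and has a sufficiently simple Brauer group. This covers all
divisorial valuations of the fields in question. We prove that their
other valuations behave in the same way, and then glue.

\section{Statements of the main results}

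We consider rings $A$ and fields $F$ subject to the following condition:

\medskip
(2.1) $A$ is an excellent Henselian local domain of dimension
$d \in \{1,2\}$, with residue field $k$ and fraction field $K$, and
$F/K$ is a finitely-generated extension of transcendence degree $2-d$.

\medskip\noindent
Finite extensions of $F$ satisfy (2.1) as well. No restriction is placed
on the characteristics of $F$ and $k$.

\begin{theo}\label{main}
Assume that {\rm (2.1)} holds and $k$ is algebraically closed. Then $F$
is absolutely stable.
\end{theo}

Since stability passes to directed unions of fields, we obtain in
particular:

\begin{coro}
Let $K$ be an algebraic extension of the maximal unramified extension of
$\mathbb Q_p$. Then the function field of every curve over $K$ is
absolutely stable.
\end{coro}

The main step in the proof of Theorem \ref{main} concerns valuations
that need not be discrete. Their Henselizations may have defect, so the
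dimension counts of \cite{Ch} are not available. We say that a valuation
$v$ \emph{dominates} a local ring if its valuation ring $O_v$ does.

\begin{theo}\label{local}
Assume that {\rm (2.1)} holds, $A$ is complete, and $k$ is algebraically
closed of characteristic $p>0$. If $\chr(F)=0$, assume that $F$ contains
a primitive $p$-th root of unity. Let $v$ be a rank one valuation of $F$
dominating $A$, with residue field $k$, and let $H$ be the Henselization
of $(F,v)$. Then, for each $\alpha \in \Br(F)$ with $p\alpha=0$, the
class $\alpha_H$ is represented by a cyclic $H$-algebra of degree $p$.
\end{theo}

The following consequence was proved by Colliot-Th\'el\`ene, Gille and
Parimala \cite{CGP} in residual characteristic zero. The primes
$p=2,3,5$ are the ones that require new arguments. We do not treat the
case $\chr(F)>0$.

\begin{coro}\label{serre}
In the setting of Theorem \ref{main}, let $\chr(F)=0$. Then
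$H^1(F,G)=1$, for every simply connected semisimple $F$-group $G$.
\end{coro}

The hypothesis on $k$ in Theorem \ref{main} is nearly necessary. In
particular, it is not enough that $k$ be separably closed.

\begin{prop}\label{sharp}
If {\rm (2.1)} holds and $F$ is absolutely stable, then $k$ is
algebraically closed or real closed.
\end{prop}

Several of our tools are adapted from earlier work. The gluing in
Section 3 is a form of the patching principle for the index
\cite{HHK1,HHK2}, and its reformulation by valuations follows
\cite{HHKP,Me}. The symbol identities of Section 4 are those underlying
the filtration of Bloch and Kato \cite{BK}, written by means of the
deformation of Artin--Schreier theory to Kummer theory \cite{SOS}. The
invariant $\theta$ of Lemma \ref{theta} is an elementary version of
Kato's refined Swan conductor \cite{Ka1}. The descent in Section 5 is
modelled on the Newton--Puiseux algorithm, and is an analogue for Brauer
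classes of Kato's construction of clean models for characters
\cite{Ka2}. We prove what is needed of these tools.

The Henselization of a valued field $(E,v)$ is denoted by $E_v$. Brauer
groups are written additively. Section 3 reduces the computation of the
index to Henselizations. Section 4 develops a calculus of symbols over a
two-dimensional regular local ring. Theorems \ref{local} and \ref{main}
are proved in Section 5, and Corollary \ref{serre} and Proposition
\ref{sharp} in Section 6.

\section{Preliminaries}

The result of \cite{Ch} on which we rely is its Corollary 5.4.

\begin{prop}[Chipchakov]\label{chip}
An {\rm HDV}-field whose residue field has type $C_1$ is absolutely
stable.
\end{prop}

Replacing $A$ by its normalization, we may assume in (2.1) that $A$ is
normal. Its completion $A'$ is then a domain, with fraction field $K'$,
say. The next lemma reduces our problems to the complete case.

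\begin{lemm}\label{approx}
The ring $F\otimes_K K'$ is a domain. If $F'$ is its fraction field,
then every $F$-variety with an $F'$-point has an $F$-point. In
particular, $\ind(B\otimes_F F')=\ind(B)$, for each $B\in s(F)$.
\end{lemm}

\begin{proof}
The ring $A$ has the approximation property \cite{Po}, so $K$ is
existentially closed in $K'$. Hence $K'/K$ is regular, which gives the
first assertion. An $F'$-point is defined over $(F\otimes_K C)[1/h]$,
for a finitely-generated $K$-subalgebra $C$ of $K'$ and some $h\ne0$.
Write $h=\sum f_i\otimes c_i$, with the $f_i$ linearly independent over
$K$ and $c_1\neq0$. There is a $K$-homomorphism $C\to K$ that does not
annihilate $c_1$, and it yields an $F$-point. For the last assertion,
apply this to the generalized Severi--Brauer varieties of $B$.
\end{proof}

In the rest of this Section, $A$ is complete and $k$ is algebraically
closed. By a \emph{model} of $F$ we mean a regular integral projective
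$A$-scheme $X$ with function field $F$ whose reduced closed fibre $Y$
has pure dimension $1$. By resolution of singularities \cite{Lip}, every
integral projective $A$-scheme with function field $F$ is dominated by a
model. Moreover, the model can be chosen so that the divisors of
finitely many given elements of $F^*$ are supported on a strict normal
crossing divisor. Consequently, if $v$ dominates $A$, then $O_v$ is the
directed union of the local rings of its centres on the models of $F$.
For $P\in Y$, we denote by $F_P$ the fraction field of the Henselization
of $\mathcal O_{X,P}$.

\begin{lemm}\label{types}
Let $v$ be a valuation of $F$ dominating $A$. Then either $v$ has rank
one and residue field $k$, or some coarsening $w$ of $v$ (possibly $v$
itself) is discrete of rank one, with a residue field of type $C_1$.
\end{lemm}

\begin{proof}
The function field of an integral curve on a model has type $C_1$.
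Indeed, it is either a function field in one variable over $k$ or a
complete discrete valued field with residue field $k$, so the theorems
of Tsen and Lang \cite{La} apply. This settles the case where $v$ is
centred at a generic point of the closed fibre of some model.

Otherwise, all centres of $v$ are closed points, and its residue field
is $k$. Suppose that $O_v$ has a nonzero nonmaximal prime $\mathfrak p$.
On a suitable model, the local ring $R$ of the centre contains a nonunit
of $O_v$ lying outside $\mathfrak p$. Then $\mathfrak p\cap R$ has
height one, and $(O_v)_{\mathfrak p}=R_{\mathfrak p\cap R}$ defines $w$.
\end{proof}

\begin{lemm}\label{glue}
Let $X$ be a model of $F$, $B\in s(F)$ and $m\in\mathbb N$. Call a point
$P\in Y$ good if $\ind(B\otimes_FF_P)$ divides $m$. Then:

{\rm (a)} A good generic point $\eta$ of $Y$ has an open neighbourhood
in $Y$ consisting of good points.

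{\rm (b)} If all points of $Y$ are good, then $\ind(B)$ divides $m$.
\end{lemm}

\begin{proof}
(a) The field $F_\eta$ is the union of the function fields of the
\'etale neighbourhoods of $\eta$ with trivial residue extension. Hence
there are an affine open $V_\eta\ni\eta$, meeting no other component of
$Y$, and an \'etale map $V'_\eta\to V_\eta$ with the following
properties. The scheme $V'_\eta$ is affine and integral, the map is an
isomorphism over $V_\eta\cap Y$, and the index of $B$ over the function
field of $V'_\eta$ divides $m$. This field embeds over $F$ in $F_P$, for
each $P\in V_\eta\cap Y$.

(b) Put $n=m\deg(B)$. Over an extension of $F$, the index of $B$ divides
$m$ if and only if $B$ has a module of dimension $n$, and such a module
is unique up to isomorphism. Fix a coherent $\mathcal O_X$-order
$\mathcal B$ in $B$, and let $\mathcal I$ be the ideal of $Y$. After
shrinking $V_\eta$ and $V'_\eta$, we can choose a
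$\mathcal B\otimes\mathcal O(V'_\eta)$-module $N_\eta$ that is free of
rank $n$ over $\mathcal O(V'_\eta)$.

Let $P$ be one of the finitely many points of $Y$ outside all $V_\eta$.
Let $R$ be the completion of $\mathcal O_{X,P}$, and $W$ a $B$-module of
dimension $n$ over the fraction field of $R$. Each minimal prime
$\mathfrak q$ of $\mathcal IR$ lies over some $\eta$. The completion
$S_{\mathfrak q}$ of $R_{\mathfrak q}$ is an algebra over the
Henselization of $\mathcal O_{X,\eta}$, and so over
$\mathcal O(V'_\eta)$. By the uniqueness noted above, we may identify
$N_\eta\otimes S_{\mathfrak q}$ with a $\mathcal B$-stable lattice in
$W\otimes_R S_{\mathfrak q}$. Take any $\mathcal B$-stable $R$-lattice
in $W$, and modify it at the finitely many primes $\mathfrak q$
(\cite{Bo}, Ch.~VII, Sect.~4.3). This gives a reflexive
$\mathcal B$-stable lattice $M_P\subset W$ with
$M_P\otimes S_{\mathfrak q}=N_\eta\otimes S_{\mathfrak q}$ for all
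$\mathfrak q$. As $R$ is regular of dimension $2$, $M_P$ is free.

Let $Y_s$ be the subscheme of $X$ defined by $\mathcal I^s$. The map
$V'_\eta\to V_\eta$ is an isomorphism over $Y_s\cap V_\eta$, and the
punctured spectrum of $R/\mathcal I^sR$ is the disjoint union of the
spectra of the rings $S_{\mathfrak q}/\mathcal I^sS_{\mathfrak q}$. By
formal gluing (\cite{St}, Tag 05E5), the reductions of the $N_\eta$ and
the $M_P$ define $\mathcal B$-modules on the $Y_s$. They are locally
free of rank $n$ and compatible as $s$ varies. By Grothendieck's
existence theorem, they come from a coherent $\mathcal B$-module on $X$
that is locally free of rank $n$. Its generic fibre is a $B$-module of
dimension $n$.
\end{proof}

\begin{prop}\label{lgp}
Let $E/F$ be an algebraic extension, $B\in s(E)$ and $m\in\mathbb N$. If
$\ind(B\otimes_EE_v)$ divides $m$ for every valuation $v$ of $E$
dominating $A$, then $\ind(B)$ divides $m$.
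\end{prop}

\begin{proof}
Descend $B$ to a finite extension of $F$ in $E$, and let $L$ range over
the finite extensions of the latter in $E$. The set $\mathcal V$ of
valuation rings of $E$ dominating $A$ is compact in the constructible
topology. For $v\in\mathcal V$, the field $E_v$ is the directed union of
the fields $L_P$, where $P$ is the centre of $v$ on a model of some $L$.
Hence one of these centres is good. By Lemma \ref{glue} (a), it lies in
a constructible set of good points; for a closed point, take the point
itself. The valuations centred in this set form an open neighbourhood of
$v$ in $\mathcal V$.

Finitely many such neighbourhoods cover $\mathcal V$. Choose a field $L$
and a model of $L$ dominating all the models involved. Each point of its
closed fibre is the centre of a member of $\mathcal V$. It therefore
lies over a good point, and so is good. Now apply Lemma \ref{glue} (b).
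\end{proof}

\section{Symbols over a two-dimensional regular local ring}

In this Section, $(R,\mm)$ is a two-dimensional regular local ring with
fraction field $F$ and an algebraically closed residue field $k$ of
characteristic $p>0$, and $x,y$ generate $\mm$. The residue of $r\in R$
is written $\bar r$.

If $\chr(F)=0$, we assume that $R$ contains a primitive $p$-th root of
unity $\zeta$. We denote by $(a,b)$ the class of the corresponding
symbol algebra of degree $p$, and put
\[
\lambda=\zeta-1,\quad \mu=\lambda^p,\quad
\wp(T)=\mu^{-1}((1+\lambda T)^p-1),\quad [f,z)=(1+\mu f,z).
\]
If $\chr(F)=p$, we put $\lambda=\mu=0$ and $\wp(T)=T^p-T$, and $[f,z)$
is the class of the usual cyclic $p$-algebra. In both cases
$\wp(T)=T^p+Th(\lambda T)$, where $h\in R[T]$ and $h(0)\in R^*$. Write
$f\oplus g=f+g+\mu fg$. The following identities hold whenever their
members are defined:

\medskip
(4.1) (a) $[f\oplus g,z)=[f,z)+[g,z)$, \ $[f,zz')=[f,z)+[f,z')$, \
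$p[f,z)=0$;

(b) $[f,-f)=0$;

(c) $[f,1+\varepsilon)=
[f\varepsilon/(1+\varepsilon),-\varepsilon(1+\mu f))$;

(d) $[\wp(g),z)=0$.

\medskip\noindent
In characteristic $p$, they follow from the presentation of the
$p$-torsion of $\Br(F)$ by the forms $f\,dz/z$ (\cite{GS}, Sect.~9.2).
In characteristic zero, (a) and (d) are clear, and (b) is the Steinberg
relation for $-\mu f$. For (c), apply the Steinberg relation to
$t=-\varepsilon(1+\mu f)$, noting that
$1-t=(1+\varepsilon)(1+\mu f\varepsilon/(1+\varepsilon))$.

Put $U=R[1/xy]^*$, and $\xx^e=x^iy^l$ for $e=(i,l)\in\ZZ^2$. Every
element of $U$ is uniquely of the form $u\xx^e$ with $u\in R^*$, and we
call $e$ its \emph{bidegree}. We order $\ZZ^2$ componentwise, so that
$e'>e$ means $e'\ge e$ and $e'\neq e$. A set $\Lambda\subset\ZZ^2$ is
\emph{admissible} if it has the following properties: it is bounded
below; $\mu\xx^e\in\mm$ for all $e\in\Lambda$; and $e'\in\Lambda$
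whenever $e'\geq e\in\Lambda$ or $pe'\in\Lambda$. Since $R$ is normal,
$\mu g^p\in\mm$ implies $\lambda g\in\mm$. Hence the sets
$\{e\ge(-n,-n)\colon\mu\xx^e\in\mm\}$, $n\in\mathbb N$, are admissible.

Given an admissible $\Lambda$, let $J$ be the $R$-module generated by
the $\xx^e$, $e\in\Lambda$. Let $G(\Lambda)$ be the abelian group with
generators $\langle f,z\rangle$, $f\in J$, $z\in U$, and with the
identities (4.1) as defining relations. Here $f,g\in J$, $z,z'\in U$ and
$\varepsilon\in\mm\cap U$; in (b) we require $f\in U$, and in (d),
$g^p\in J$. The rule $\langle f,z\rangle\mapsto[f,z)$ defines a
homomorphism $G(\Lambda)\to\Br(F)$.

A \emph{term of bidegree} $e=(i,l)\in\Lambda$ is a generator
$\langle u\xx^e,z\rangle$ with $u\in R^*$, or its image in $\Br(F)$. If
$z$ has bidegree $(i',l')$, the \emph{coefficient} of the term is
\[
(il'-i'l)\,\bar u\in k .
\]
The term is \emph{essential} if its coefficient is nonzero. It is
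\emph{regular} if $l>0$ or $l=l'=0$. Note that an essential regular term
has $l\ge1$.

\begin{lemm}\label{one}
Let $e\in\Lambda$, and let $N_e$ be the subgroup of $G(\Lambda)$
generated by the terms of bidegree $>e$. Then:

{\rm (a)} Every element of $G(\Lambda)$ is a sum of terms.

{\rm (b)} For $r\in R$, the class of $\langle r\xx^e,z\rangle$ modulo
$N_e$ depends only on $\bar r$ and on the bidegree of $z$ modulo $p$,
and is additive in each of them.

{\rm (c)} If $e\notin p\ZZ^2$, a sum of terms of bidegree $e$ is
congruent modulo $N_e$ to zero or to an essential term of bidegree $e$.
If $e\in p\ZZ^2$, it is congruent to a sum of terms of bidegree $e/p$.

If the terms given in {\rm (c)} are regular, then all terms produced,
including those from $N_e$, can be taken regular.
\end{lemm}

\begin{proof}
For $f,g\in J$ we have $f+g=f\oplus g(1+\mu f)^{-1}$. Put $w=\xx^e$. If
$r\in\mm$, then $rw=w\oplus uw$, where $u=(r-1)(1+\mu w)^{-1}$ is a
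unit. These two formulae prove (a). They also show that
$\langle f,z\rangle\in N_e$ for $f\in w\mm=xwR+ywR$. As $\mu w\in\mm$,
the assertions of (b) about $\bar r$ follow.

The same formulae, written multiplicatively, show that $1+\mm$ is
generated by the elements $1+\varepsilon$ with
$\varepsilon\in xR^*\cup yR^*$. Since $k$ is perfect,
$R^*=R^{*p}(1+\mm)$. Hence, by (4.1) (a) and (c),
$\langle rw,z\rangle\in N_e$ for every $z\in R^*$. This completes the
proof of (b).

Suppose that $e\notin p\ZZ^2$, and choose $e^*\in\ZZ^2$ with
$\det(e,e^*)\equiv1\pmod p$. By (b) and (4.1) (b),
$\langle uw,w\rangle\equiv\langle uw,-uw\rangle=0$. It follows from (b)
that a sum of terms of bidegree $e$ is congruent to
$\langle cw,\xx^{e^*}\rangle$, where $\bar c$ is the sum of their
coefficients. This is an essential term if $\bar c\ne0$, and lies in
$N_e$ otherwise.

Suppose now that $e=pe'$. Given $u\in R^*$, choose $u_1\in R^*$ with
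$\bar u_1^p=\bar u$, and put $g=u_1\xx^{e'}$. Then $\lambda g\in\mm$ and
$\wp(g)=g^p\oplus u_2g$, where $u_2=h(\lambda g)(1+\mu g^p)^{-1}\in R^*$.
By (b) and (4.1) (d),
$\langle uw,z\rangle\equiv\langle g^p,z\rangle
=(p-1)\langle u_2g,z\rangle$. This proves (c).

Finally, let the given terms be regular and $e=(i,l)$. If $l>0$, every
bidegree occurring above has a positive second coordinate. If $l=0$, the
given terms have coefficient zero, so $\xx^{e^*}$ is not needed. All
second entries then lie in $R[1/x]^*$, except in the terms obtained from
(4.1) (c) with $\varepsilon\in yR^*$. The bidegrees of these terms have
a positive second coordinate.
\end{proof}

\begin{lemm}\label{normal}
Let $\varphi(i,l)=\varphi_1i+\varphi_2l$, where
$\varphi_1,\varphi_2>0$ are real numbers. Every $\beta\in G(\Lambda)$ is
a sum of essential terms of pairwise distinct bidegrees $e$ with
$\varphi(e)<0$, and of terms of bidegrees $e$ with $\varphi(e)\ge0$. If
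$\beta$ is a sum of regular terms, all these terms can be taken regular.
\end{lemm}

\begin{proof}
Only finitely many $e\in\Lambda$ satisfy $\varphi(e)<0$. Write $\beta$
as a sum of terms, and apply Lemma \ref{one} (c) to these $e$ in order
of increasing $\varphi(e)$. Each step leaves at most one term of
bidegree $e$, which is essential. The other terms it produces have
larger values of $\varphi$, because $\varphi(e/p)>\varphi(e)$ when
$\varphi(e)<0$.
\end{proof}

The next lemma allows us to recognize a leading term after a change of
parameters. Let $a\ge1$ satisfy $\mu x^{-a}\in xR$. The set
$\Lambda_a=\{(i,l)\colon i\ge-a,\ l\ge0\}$ is admissible, with
$J=x^{-a}R$. The ring $R/xR$ has characteristic $p$, and we identify its
completion with $k[[y]]$ by fixing a coefficient field. For $f\in J$,
let $\tilde f$ be $x^{-a}$ times the image of $x^af$ in $k[[y]]$. For
$z\in U$ of bidegree $(i',l')$, let $z^{\circ}$ be $x^{i'}$ times the
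image of $x^{-i'}z$ in $k((y))$. Using formal differentiation in
$k((y))[x,x^{-1}]$, define $\theta\langle f,z\rangle\in k[[y]]$ by
\[
d\tilde f\wedge\frac{dz^\circ}{z^\circ}=
\theta\langle f,z\rangle\,x^{-a}\,\frac{dx}{x}\wedge\frac{dy}{y}.
\]

\begin{lemm}\label{theta}
The map $\theta$ extends to a homomorphism $G(\Lambda_a)\to k[[y]]$. It
vanishes on the terms of bidegree $(i,l)$ with $i>-a$. On a term of
bidegree $(-a,l)$ and coefficient $c$, its value is congruent to $cy^l$
modulo $y^{l+1}$.
\end{lemm}

\begin{proof}
The values on terms are immediate from the definition, so we check the
relations. Relation (4.1) (a) is respected because $\mu fg\in xJ$. In
(b), either $\tilde f=0$ or $\tilde f=f^\circ$. In (c), both sides give
zero if $x$ divides $\varepsilon$. Otherwise we use
$(1+\mu f)^\circ=1$ and the identity
\[
d\tilde f\wedge\frac{d\varepsilon^\circ}{1+\varepsilon^\circ}
=d\Bigl(\frac{\tilde f\varepsilon^\circ}{1+\varepsilon^\circ}\Bigr)
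\wedge\frac{d\varepsilon^\circ}{\varepsilon^\circ}.
\]
In (d), the condition $g^p\in J$ implies $g\in xJ$ and $\lambda g\in R$.
Hence $\wp(g)\equiv g^p\pmod{xJ}$, so $\widetilde{\wp(g)}$ is zero or a
$p$-th power.
\end{proof}

Now let $v$ be a real valuation of $F$ dominating $R$, with residue
field $k$, and put $H=F_v$. If $v(f)\ge0$, then $\wp(T)-f$ has a
separable reduction, and so has a root in $H$. Therefore:

\medskip
(4.2) $[f,z)_H=0$ whenever $v(f)\ge0$.

\medskip\noindent
We say that $\alpha_H$ is a \emph{symbol} if it equals $[f,z)_H$ for
some $f,z\in F$.

\begin{lemm}\label{newton}
Let $\alpha\in\Br(F)$. Then $\alpha_H$ is a symbol in each of the
following cases:

{\rm (a)} $\alpha$ is the sum of an essential term $[f,z)$ of bidegree
$e$ and of terms of bidegrees $>e$;

{\rm (b)} $\chr(F)=0$ and $\alpha$ is the sum of $(x^c,y)$, where
$p\nmid c$, and of classes $(1+g,z)$ with $g\in\mm$, $z\in U$.
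\end{lemm}

\begin{proof}
(a) For $n\ge1$, let $M_n$ be the subgroup of $\Br(F)$ generated by the
terms of bidegrees $e+(i,l)$ with $i,l\geq0$ and $i+l\ge n$. By (4.2),
$M_n$ dies over $H$ for large $n$. It therefore suffices to prove, by
induction on $n$, that
\[
\alpha\equiv[f',z')\pmod{M_n}\quad\text{for some }
f'\in f(1+\mm),\ z'\in z(1+\mm).
\]
For $n=1$ this is the hypothesis. Since $[f,z)$ is essential, the
bidegrees of $f$ and $z$ form a basis of $\ZZ^2/p\ZZ^2$. By Lemma
\ref{one} (b), the $p$-torsion group $M_n/M_{n+1}$ is thus generated by
the classes $[f\varepsilon,z)$ and $[f\varepsilon,f)$, where
$\varepsilon\in U$ has bidegree $(i,l)$ with $i,l\ge0$ and $i+l=n$. We
absorb these generators into $[f',z')$ one at a time. Modulo $M_{n+1}$,
\[
[f',z')+[f\varepsilon,z)\equiv[f'\oplus f\varepsilon,z').
\]
Also, (4.1) (b) gives $[f\varepsilon,f)=-[f\varepsilon,-\varepsilon)$,
while (4.1) (c) and Lemma \ref{one} (b) give
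$[f',1+\varepsilon)\equiv[f\varepsilon,-\varepsilon)$. Hence
\[
[f',z')+[f\varepsilon,f)\equiv[f',z'(1+\varepsilon)^{-1}).
\]
The new entries still lie in $f(1+\mm)$ and $z(1+\mm)$, which completes
the induction.

(b) Let $M_n$ be generated by the classes $(1+g,z)$ with $g\in\mm^n$,
$z\in U$. Again $M_n$ dies over $H$ for large $n$. By (4.1) (c) and the
description of $R^*$ in the proof of Lemma \ref{one}, we have
$(1+g,u)\in M_{n+1}$ for $g\in\mm^n$, $u\in R^*$. Hence $M_n/M_{n+1}$ is
generated by the classes $(1+g,y)$ and $(x^c,1+g)$, $g\in\mm^n$. For
$x'\in x^c(1+\mm)$ and $y'\in y(1+\mm)$, we have modulo $M_{n+1}$
\begin{align*}
(x',y')+(1+g,y)&\equiv(x'(1+g),y'),\\
(x',y')+(x^c,1+g)&\equiv(x',y'(1+g)).
\end{align*}
The assertion follows by induction, as in (a).
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{local}]
We assume that $\alpha_H$ is not a symbol and derive a contradiction. A
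\emph{presentation} of $\alpha_H$ consists of the following data:
\begin{itemize}
\item a ring $R$ with parameters $x,y$ as in Section 4, having fraction
field $F$ and residue field $k$, and dominated by $v$;
\item a finite set $\Sigma\subset\ZZ^2$ and, for each $e\in\Sigma$, an
essential term $[f_e,z_e)$ of bidegree $e$, such that
$\alpha_H=\sum_{e\in\Sigma}[f_e,z_e)_H$.
\end{itemize}
By the definition of a term, $\mu f_e\in\mm$. The presentation has
\emph{type} $(j,a)$, where $j,a\in\mathbb N$, if $(-a,j)\in\Sigma$ and
every $(i,l)\in\Sigma$ satisfies $i\ge-a$ and $l\ge1$.

We first show that a presentation exists. The class $\alpha$ is a sum of
classes $(f,z)$ if $\chr(F)=0$, by the Merkurjev--Suslin theorem, and of
classes $[f,z)$ if $\chr(F)=p$ (\cite{GS}, Chaps.~8, 9). In both cases
we may take $f,z\in F^*$. Choose a model on which the divisors of all
these entries, and of $\lambda$ if $\chr(F)=0$, are supported on a
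strict normal crossing divisor. The centre of $v$ is a closed point,
because the residue field of $v$ is $k$. Let $R$ be its local ring, and
choose $x,y$ so that all these elements lie in $U$.

If $\chr(F)=p$, then $\alpha$ is a sum of terms. If $\chr(F)=0$, use
bilinearity, the relation $(z,z)=(-1,z)$ and the equality
$R^*=R^{*p}(1+\mm)$. They show that $\alpha$ is the sum of some
$(x^c,y)$ and of classes $(1+g,z)$ with $g\in\mm$, $z\in U$. By Lemma
\ref{newton} (b), $p$ divides $c$. Since $\mu\in U$, the set
$\Lambda=\{e\colon\mu\xx^e\in\mm\}$ is admissible, with
$J=\mu^{-1}\mm$, and $\alpha$ comes from $G(\Lambda)$. In either
characteristic, Lemma \ref{normal} with $\varphi(e)=v(\xx^e)$, combined
with (4.2), now yields a presentation.

Consider any presentation. Let $\gamma$ be the least of the values
$v(\xx^e)$, $e\in\Sigma$, and $\Sigma_0$ the set of those $e\in\Sigma$
at which it is attained. By (4.2), $\Sigma$ is nonempty and $\gamma<0$.
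Let $b$ be the difference between the largest and the smallest second
coordinates of the elements of $\Sigma_0$. We prove the following:

\medskip
(5.1) The ratio $v(y)/v(x)$ is rational. If $q$ is its denominator, then
$\alpha_H$ has a presentation of type $(j',a')$, where
$a'=-q\gamma/v(x)$ and $j'-1\le b/q$.

\medskip
As long as $v(x)\ne v(y)$, the quadratic transform of $R$ along $v$ has
parameters $x,y/x$ or $x/y,y$. The new parameters form a basis of the
group $x^{\ZZ}y^{\ZZ}$. Hence terms remain terms, and their coefficients
change at most by a common sign. Repeating this operation runs Euclid's
algorithm on $v(x),v(y)$.

Suppose that $v(y)/v(x)$ is irrational. Then $\Sigma_0$ consists of a
single element $e$, and the algorithm does not stop. After finitely many
steps, each $\xx^{e'-e}$ with $e'\in\Sigma\setminus\{e\}$, having
positive value, becomes a monomial with nonnegative powers in the new
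parameters. Lemma \ref{newton} (a) then shows that $\alpha_H$ is a
symbol, contrary to our assumption.

Thus $v(y)/v(x)=r/q$, with $r,q$ coprime positive integers. The
algorithm ends with parameters $x_1,y_1$ of common value $v(x)/q$. The
monomial $\tau=y_1/x_1$ equals $(y^q/x^r)^{\pm1}$. Choose $c\in R^*$
having the same residue as $\tau$ in $k$. The next quadratic transform
$R'$ along $v$ has parameters $x'=x_1$ and $y'=\tau-c$, and it satisfies
$\tau\in R'^*$ and $\mm\subset x'R'$.

The elements $x',\tau$ form a basis of $x^{\ZZ}y^{\ZZ}$. Therefore each
of $f_e$, $z_e$ is a unit of $R'$ times a power of $x'$. The least power
occurring among the $f_e$ is $x'^{-a'}$, and it occurs exactly for
$e\in\Sigma_0$. As $\mu f_e\in\mm$, we have $\mu x'^{-a'}\in x'R'$.
Hence
\[
\beta=\sum_{e\in\Sigma}\langle f_e,z_e\rangle
\]
is a sum of regular terms in the group $G(\Lambda_{a'})$ formed with
respect to $R',x',y'$.

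We compute $\theta(\beta)$. The image of $R$ in $R'/x'R'$ is a copy of
$k$, which we take as the coefficient field. Units of $R$ then become
constants in $k[[y']]$, and $\tau$ becomes $\bar c+y'$. For
$e\in\Sigma_0$, write $\xx^e=x'^{-a'}\tau^{n_e}$, and let $c_e\in k^*$
be the coefficient of $[f_e,z_e)$ with respect to $x,y$. Then
\[
d\tilde f_e\wedge\frac{dz_e^\circ}{z_e^\circ}
=\pm c_e\,x'^{-a'}\tau^{n_e}\,\frac{dx'}{x'}\wedge\frac{d\tau}{\tau},
\]
where the sign is the determinant of the change of basis and does not
depend on $e$. Since $d\tau/\tau=(y'/\tau)\,dy'/y'$, it follows that
\[
\theta(\beta)=\pm\frac{y'}{\tau}\sum_{e\in\Sigma_0}c_e\tau^{n_e}.
\]
The integers $n_e$ are distinct, and the largest and the smallest of
them differ by $b/q$. So the sum is a nonzero Laurent polynomial in
$\tau$, and it vanishes at $\tau=\bar c$ to order at most $b/q$. Thus
the order $j'$ of $\theta(\beta)$ in $k[[y']]$ satisfies
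$0\le j'-1\le b/q$.

Apply Lemma \ref{normal} to $\beta$, with $\varphi(i,l)=i+\delta l$,
where $\delta>0$ satisfies $\delta\le v(y')/v(x')$ and $\delta j'<a'$.
The terms with $\varphi\ge0$ have $l\ge0$, so their first entries have
nonnegative value, and they die over $H$ by (4.2). The remaining terms
are essential and regular. They form a presentation whose set $\Sigma'$
lies in $\{i\ge-a',\ l\ge1\}$.

By Lemma \ref{theta}, a term with $\varphi\ge0$ contributes to
$\theta(\beta)$ an element of order at least $a'/\delta>j'$. An
essential term of bidegree $(-a',l)$ contributes an element of order
exactly $l$, and these $l$ are distinct. The other terms contribute
zero. As $\theta(\beta)$ has order $j'$, we conclude that
$(-a',j')\in\Sigma'$. This proves (5.1).

\medskip
By (5.1), there are presentations having a type. Choose one whose type
$(j,a)$ is lexicographically least. If $j=1$, then every other element
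of $\Sigma$ is $>(-a,1)$, so $\alpha_H$ is a symbol by Lemma
\ref{newton} (a). Hence $j\ge2$. Each $(i,l)\in\Sigma_0$ satisfies
$i\ge-a$ and
\[
iv(x)+lv(y)\le-av(x)+jv(y),
\]
which gives $1\le l\le j$. Therefore $b\le j-1$ and $\gamma>-av(x)$. Now
(5.1) provides a presentation of type $(j',a')$ with
\[
j'-1\le(j-1)/q\qquad\text{and}\qquad a'<qa.
\]
If $q\ge2$, then $j'<j$. If $q=1$, then $j'\le j$ and $a'<a$. Both cases
contradict the choice of $(j,a)$, so Theorem \ref{local} is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Condition (2.1) is preserved by finite extensions, so it is enough to
prove that $F$ is stable. By Lemma \ref{approx}, we may assume that $A$
is complete. It suffices to show, for all such fields and all primes
$\ell$, that a class of exponent $\ell$ has index $\ell$. Indeed, let
$\alpha$ have exponent $\ell^n$. Then $\ell^{n-1}\alpha$ is split by an
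extension $L$ of degree $\ell$, and $\alpha_L$ has exponent dividing
$\ell^{n-1}$. Induction gives $\ind(\alpha)\mid\ell^n$, and primary
decomposition gives the general case.

Let then $\alpha$ have prime exponent $\ell$. If $\ell\ne\chr(F)$, we
may adjoin a primitive $\ell$-th root of unity, since an extension of
degree prime to $\ell$ preserves the index. By Proposition \ref{lgp}, we
need only show that the index of $\alpha$ over $F_v$ divides $\ell$, for
each valuation $v$ dominating $A$. We distinguish the cases of Lemma
\ref{types}.

Suppose that $v$ has a discrete coarsening $w$ with a residue field of
type $C_1$. Then $F_w$ embeds in $F_v$, and Proposition \ref{chip}
applies.

Suppose that $v$ has rank one and residue field $k$. If $\ell=\chr(k)$,
we use Theorem \ref{local}. If $\ell\neq\chr(k)$, write $\alpha$ as a
sum of symbols of degree $\ell$. As in the preceding proof, their
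entries are units times monomials in parameters $x,y$ at the centre of
$v$ on a suitable model. Units are $\ell$-th powers in $F_v$, so over
$F_v$ the class $\alpha$ is a multiple of the symbol of degree $\ell$
with entries $x,y$. This completes the proof.
\end{proof}

\section{Simply connected groups, and the hypothesis on $k$}

We use the following results, in which $L$ is a field of characteristic
zero and $G_0$ is the split group of type $E_8$.

\medskip
(6.1) (a) If $\cd(L)\le2$ and $L$ is absolutely stable, then
$H^1(L,G)=1$ for each simply connected semisimple $L$-group $G$ without
factors of type $E_8$ (\cite{CGP}, Theorem 1.2).

(b) If $\cd(L)\le2$, then a $G_0$-torsor over $L$ that is split by a
cyclic extension of degree $2$, $3$ or $5$ is trivial (\cite{Gi},
Th\'eor\`eme 11).

(c) If $\cd_\ell(L)\le1$ for $\ell=2,3,5$, then $H^1(L,G_0)=1$
(\cite{Se}, Sect.~4.4).

\begin{proof}[Proof of Corollary \ref{serre}]
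By Lemma \ref{approx}, we may assume that $A$ is complete. We have
$\cd(F)\le2$. For $d=1$ this holds because $K$ has type $C_1$; for $d=2$
see \cite{Sa}, Sect.~5, and \cite{GO}. By Shapiro's lemma, we may assume
that $G$ is absolutely almost simple. In view of Theorem \ref{main} and
(6.1) (a), only type $E_8$ remains. As $G_0$ is its own automorphism
group, it suffices to prove that $H^1(F,G_0)=1$.

Let $E$ be the smallest algebraic extension of $F$ that contains all
square, cube and fifth roots of each of its elements. This tower of
roots plays the role of the tower that makes the residue field perfect
in \cite{Ch}, Sect.~4. We show that $\cd_\ell(E)\le1$ for
$\ell\in\{2,3,5\}$, i.e. that $\Br(E')$ has no $\ell$-torsion for any
finite extension $E'/E$.

Let $v$ be a valuation of $E'$ dominating $A$. By Lemma \ref{types}, it
has a rank one coarsening $w$ whose residue field is algebraic over $k$
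or over a $C_1$-field. The residue field of $(E,w)$ therefore has
cohomological dimension at most $1$. If its characteristic is not
$\ell$, then the inertia group of $E_w$ has order prime to $\ell$,
because $w(E^*)$ is $\ell$-divisible. Hence $\cd_\ell(E_w)\le1$. If its
characteristic is $\ell$, then the completion of $(E,w)$ is perfectoid,
because every element of $E$ is an $\ell$-th power. By \cite{Sch},
Theorem 3.7, the absolute Galois group of $E_w$ is then that of a field
of characteristic $\ell$, and again $\cd_\ell(E_w)\le1$. As $E'_v$ is
algebraic over $E_w$, the group $\Br(E'_v)$ has no $\ell$-torsion. By
Proposition \ref{lgp} with $m=1$, neither has $\Br(E')$.

By (6.1) (c), every $G_0$-torsor over $F$ becomes trivial over $E$. It
is therefore trivial over the top of a finite tower of cyclic extensions
of degrees $2$, $3$ or $5$; note that the cube and fifth roots of unity
are reached by quadratic steps. Applying (6.1) (b) to each step, from
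the top down, we see that the torsor is trivial over $F$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
Blow up a closed point of a regular projective $A$-scheme with function
field $F$. The exceptional curve defines a discrete valuation $w$ of $F$
with residue field $k'(t)$, where $k'/k$ is finite. The field $F_w$ is
algebraic over $F$, so it is absolutely stable. By \cite{Ch}, Corollary
5.1, $k'(t)$ is almost perfect and quasilocal. The former property
implies that $k'$ is perfect. The latter means that, over any finite
extension of $k'(t)$, every cyclic extension of prime degree $\ell$
embeds in every central division algebra of degree $\ell$.

Suppose that $k'$ is not algebraically closed. Then some finite
extension $k''$ of $k'$ has a cyclic extension $Z$ of prime degree
$\ell$. If $\ell\ne\chr(k)$, we may assume that $k''$ contains the
$\ell$-th roots of unity. The cyclic algebra over $k''(t)$ defined by
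$Z$ and $t$ remains a division algebra over $k''((t))$. On the other
hand, $k''((t))$ contains a cyclic extension of $k''(t)$ of degree
$\ell$. It is generated by a root of $T^\ell-1-t$ if $\ell\neq\chr(k)$,
and by a root of $T^\ell-T-t$ otherwise. This extension does not split
the algebra, so it does not embed in it, a contradiction. Hence $k'$ is
algebraically closed, and the Artin--Schreier theorem completes the
proof.
\end{proof}

\end{document}
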